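\documentclass{amsart}
\usepackage{amssymb,amsmath,mathrsfs,enumerate}
\allowdisplaybreaks

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\F}{\mathscr F}
\newcommand{\K}{\mathscr K}
\newcommand{\calL}{\mathscr L}
\newcommand{\e}{\varepsilon}
\newcommand{\one}{\mathbf 1}
\newcommand{\lb}{\langle}
\newcommand{\rb}{\rangle}
\newcommand{\nnn}{|\!|\!|}

\begin{document}

\title[Stochastic evolution equations with measurable drift]
{Maximal regularity and pathwise uniqueness for stochastic evolution equations with measurable drift}
\author{Claude}
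\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove strong existence and pathwise uniqueness, for every initial value, for the equation
$$
\left\{\begin{aligned}
dX(t)+AX(t)\,dt&=A^{\gamma}B(t,X(t))\,dt+A^{-\delta}\,dW(t),\qquad t\in[0,T],\\
X(0)&=x_0,
\end{aligned}\right.
$$
in a Hilbert space. Here $-A$ generates an analytic semigroup, $W$ is a cylindrical Brownian motion, the linear equation is assumed to be solvable, $\gamma+\delta<\frac12$, and $B$ is merely bounded and Borel measurable. For $\gamma=\delta=0$ any $C_0$-semigroup is allowed. This case is Veretennikov's theorem in infinite dimensions, which Da Prato, Flandoli, Priola and R\"ockner proved for almost every initial value. On the critical line $\gamma+\delta=\frac12$ we prove pathwise uniqueness for locally H\"older continuous $B$. The main tool is a dimension-free maximal $L^2$-regularity estimate for the Kolmogorov equation along the trajectories of the solution.
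\end{abstract}

\subjclass[2020]{Primary: 60H15. Secondary: 35R15, 35R60, 47D06, 60H50}
\keywords{Maximal regularity, stochastic evolution equations, pathwise uniqueness, measurable drift, regularisation by noise}
\maketitle

\section{Introduction}

A theorem of Veretennikov \cite{Ver}, which builds on work of Zvonkin \cite{Zvo}, states that the equation $dX=B(t,X)\,dt+dW$ in $\R^d$ has a unique strong solution whenever $B$ is bounded and measurable. Its counterpart in a Hilbert space concerns the problem
\begin{equation}\label{eq:intro}
dX(t)+AX(t)\,dt=B(t,X(t))\,dt+dW(t),\qquad X(0)=x_0,
\end{equation}
with $W$ a cylindrical Brownian motion.

Gy\"ongy and Pardoux \cite{GP} treated the scalar heat equation on an interval with a drift of Nemytskii type. For general drifts, pathwise uniqueness was obtained by Da Prato and Flandoli \cite{DF} under a H\"older condition and by Wang \cite{Wang} under a Dini condition. Bounded measurable drifts were reached by Da Prato, Flandoli, Priola and R\"ockner \cite{DFPR}, but only for $\mu$-almost every $x_0$, where $\mu$ is the invariant Gaussian measure of the linear equation. The restriction arises because second derivatives in the Kolmogorov equation are estimated in $L^p(\mu)$, and in infinite dimensions no Sobolev embedding leads from there to a prescribed starting point. To the best of our knowledge, it has remained open whether uniqueness holds for every $x_0$.

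We show that it does. Our main result, Theorem \ref{thm:main}, applies to \eqref{eq:intro} for every $C_0$-semigroup for which the linear equation is solvable. It also covers
\begin{equation}\label{eq:intro2}
dX(t)+AX(t)\,dt=A^\gamma B(t,X(t))\,dt+A^{-\delta}\,dW(t),\qquad \gamma+\delta<\tfrac12,
\end{equation}
where Girsanov's theorem is unavailable, and it gives Lipschitz dependence on the initial value in mean square. Unbounded drifts and the critical case $\gamma+\delta=\frac12$ are considered in Section \ref{sec:ext}.

The scheme of the proof resembles that of van Neerven, Veraar and Weis \cite{NVW}. They handle nonlinearities of borderline order in three moves. One proves a linear estimate with no loss of regularity, shows that the nonlinearity has a small Lipschitz constant on the corresponding space of processes, and removes variable coefficients by freezing them on short time intervals. Their coefficients are Lipschitz continuous, so their theorems do not apply here.

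The It\^o--Tanaka trick \cite{FGP} replaces the drift by a stochastic integral of $Du(t,X(t))$, where $u$ solves a Kolmogorov equation with a measurable right-hand side $F$. Pointwise estimates fall short of Lipschitz continuity of $Du$ by a logarithm. In Theorem \ref{thm:MR} we prove the maximal regularity estimate
$$
\|Du(\cdot,X)-Du(\cdot,Y)\|_{L^2((0,T)\times\Omega;\calL_2)}
\le C\,\|F\|_{L^2_tL^\infty_x}\,\nnn X-Y\nnn_\alpha .
$$
Here $\calL_2$ denotes the Hilbert--Schmidt operators and $\nnn\cdot\nnn_\alpha$ measures an arbitrarily small amount of H\"older regularity in time. The stochastic integral returns more time regularity than this, so on a short interval the Lipschitz constant is small.

Several devices are borrowed. A transformation which depends on the terminal time is used in \cite{AMP}. Interpolation between two solutions is classical and appears in \cite{DFPR}. The estimate for a fixed direction in $\R^d$ is a form of Davie's inequality \cite{Davie}, and freezing a random direction at an earlier time is familiar from stochastic sewing \cite{Le}. Switching off the drift just before the time of observation comes from \cite{DR,FP}.

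\subsection{Applications}
Section \ref{sec:appl} contains two examples.

\subsubsection{Reaction-diffusion systems}
For systems in space dimension $d\le3$ with suitably coloured noise we allow any bounded measurable drift, local or not.

\subsubsection{Fourth order equations}
For fourth order equations with space-time white noise in dimension $d\le3$ we allow a drift ${\rm div}\,f(u)$ with $f$ bounded and measurable. We also obtain pathwise uniqueness for the Cahn--Hilliard drift $\Delta f(u)$ with $f$ H\"older continuous.

\section{Preliminaries}

All Hilbert spaces are real and separable. We write $|\cdot|$ for their norms, including Hilbert--Schmidt norms, and $\|\cdot\|_2$ for norms in $L^2(\Omega)$. The filtration $(\F_t)_{t\ge0}$ satisfies the usual conditions, $\E_t$ is the conditional expectation given $\F_t$, and $T>0$ is fixed.

\subsection{The linear part}
We use three Hilbert spaces: the state space $E$, the space $H$ which carries the noise, and the space $V$ in which $B$ takes values. Let $W_H$ be an $(\F_t)$-cylindrical Brownian motion in $H$. We assume the following, with constants $M\ge1$ and $\beta\in[0,\frac12]$.

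\begin{enumerate}
\item[(HS)] $H$ is continuously embedded in $E$. The operator $-A$ generates a $C_0$-semigroup $S$ on $E$ which restricts to a $C_0$-semigroup on $H$. Moreover, $\|S(t)\|_{\calL(H)}\le M$ for $t\le T+1$, and
$$\int_0^T|S(t)|^2_{\calL_2(H,E)}\,dt<\infty .$$
\item[(HR)] The operators $R(t)\in\calL(V,H)$, $t>0$, satisfy $R(t+s)=S(t)R(s)$, and $\|R(t)\|\le Mt^{-\beta}$ for $t\le T+1$.
\end{enumerate}

One should think of $R(t)$ as $S(t)\Lambda$, where $\Lambda$ is a possibly unbounded operator in front of the drift. For $h\in H$, $|h|$ always means the norm of $H$. The stochastic convolution
$$Z_t=\int_0^tS(t-s)\,dW_H(s)$$
is mean square continuous in $E$. We fix a version which is progressively measurable for the augmented filtration of $W_H$.

\subsection{The Ornstein--Uhlenbeck semigroup}
Let $\K$ be a Hilbert space and let $\varphi:E\to\K$ be bounded and Borel. The operators
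$$P_\tau\varphi(x)=\E\,\varphi(S(\tau)x+Z_\tau)$$
form a semigroup. Below, $0<\tau\le T+1$. For $h\in H$ put
$$\xi_\tau(h)=\frac1\tau\int_0^\tau\lb S(r)h,dW_H(r)\rb_H,\qquad\text{so that}\quad \|\xi_\tau(h)\|_2\le M\tau^{-1/2}|h|.$$
Adding the drift $\tau^{-1}S(r)h$ to $W_H$ adds $S(\tau)h$ to $Z_\tau$. By the Cameron--Martin formula,
\begin{equation}\label{eq:CM}
P_\tau\varphi(x+h)=\E\big[\varphi(S(\tau)x+Z_\tau)\exp\big(\xi_\tau(h)-\tfrac12\|\xi_\tau(h)\|_2^2\big)\big].
\end{equation}
Hence $P_\tau\varphi$ is \emph{smooth}, by which we mean that it has bounded derivatives of all orders along $H$. We write $D_h$ for the derivative in the direction $h\in H$, and $D$ for the operator $h\mapsto D_h$. From \eqref{eq:CM} we obtain the standard bounds
\begin{align}
|D_h^jP_\tau\varphi|&\le C\tau^{-j/2}|h|^j(P_\tau|\varphi|^2)^{1/2},\qquad j=0,1,2,\label{eq:Dj}\\
|DP_\tau\varphi|_{\calL_2(H,\K)}&\le M\tau^{-1/2}(P_\tau|\varphi|^2)^{1/2},\label{eq:HS}\\
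|P_\tau\varphi(x+h)|&\le e^{M^2|h|^2/(2\tau)}(P_\tau|\varphi|^2(x))^{1/2}.\label{eq:Har}
\end{align}
The first and the third are Cauchy--Schwarz inequalities. So is the second when $\K=\R$, and the general case follows by summing its square over the coordinates of $\varphi$. For smooth $\varphi$ we have
\begin{equation}\label{eq:comm}
D_hP_\tau\varphi=P_\tau D_{S(\tau)h}\varphi .
\end{equation}

The derivative of $P_\tau\varphi$ in the formal direction $\Lambda v$ is defined by
$$N_\tau\varphi(x)v=P_{\tau/2}\big(D_{R(\tau/2)v}P_{\tau/2}\varphi\big)(x),\qquad v\in V.$$
By \eqref{eq:comm}, $(N_\tau\varphi)v=P_\tau D_{R(\tau)v}\varphi$ for smooth $\varphi$, and $N_{\tau+\e}\varphi=N_\tau P_\e\varphi$ in general. By \eqref{eq:Dj} and $P_{\tau/2}=P_{\tau/4}P_{\tau/4}$,
\begin{equation}\label{eq:N}
\|N_\tau\varphi(x)\|_{\calL(V,\K)}\le C\tau^{-\frac12-\beta}\min\big\{(P_\tau|\varphi|^2(x))^{1/2},\ \|P_{\tau/4}\varphi\|_\infty\big\}.
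\end{equation}
In particular, if $\varphi_n\to\varphi$ boundedly and pointwise, then $P_\tau\varphi_n$, $DP_\tau\varphi_n$ and $N_\tau\varphi_n$ converge boundedly and pointwise as well.

Given $t\in(0,T]$ and a Borel function $F:[0,t)\times E\to\K$, we write $F_r=F(r,\cdot)$ and put
\begin{equation}\label{eq:pot}
\begin{gathered}
u(s,x)=\int_s^tP_{r-s}F_r(x)\,dr,\\
Du(s,x)=\int_s^tDP_{r-s}F_r(x)\,dr,\qquad
Nu(s,x)v=\int_s^tN_{r-s}F_r(x)v\,dr,
\end{gathered}
\end{equation}
whenever the integrals converge. We call $u$ the \emph{potential} of $F$. It is the mild solution of the backward Kolmogorov equation with right-hand side $F$ and $u(t,\cdot)=0$.

\subsection{Admissible processes}
Fix $K\ge0$. A process $X$ is called \emph{admissible}, with \emph{drift} $b$, if
$$X_t=S(t)X_0+\int_0^tR(t-s)b_s\,ds+Z_t,\qquad t\in[0,T],$$
where $X_0$ is $\F_0$-measurable and $E$-valued, and $b$ is progressively measurable and $V$-valued with $|b|\le K$. Convex combinations of admissible processes are admissible.

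Unless stated otherwise, constants $C$ depend only on $M$, $\beta$, $K$ and an upper bound for $T$.

\begin{lemma}\label{lem:Ito}
Let $X$ be admissible and let $\varphi:E\to\K$ be bounded and Borel. If $0\le s_0\le s_1\le T$ and $s_1<r\le T+1$, then almost surely
\begin{equation}\label{eq:Ito}
\begin{aligned}
P_{r-s_1}\varphi(X_{s_1})=P_{r-s_0}\varphi(X_{s_0})&+\int_{s_0}^{s_1}N_{r-s}\varphi(X_s)b_s\,ds\\
&+\int_{s_0}^{s_1}DP_{r-s}\varphi(X_s)\,dW_H(s).
\end{aligned}
\end{equation}
For $\varphi=e^{i\lb\cdot,z\rb_E}$ with $z\in E$ one may also take $s_1=r$.
\end{lemma}

\begin{proof}
Let $\varphi=e^{i\lb\cdot,z\rb_E}$. Up to modification, $y_s=\lb S(r-s)X_s,z\rb_E$ is an It\^o process with
$$dy_s=\lb R(r-s)b_s,z\rb_E\,ds+\lb S(r-s)^*z,dW_H(s)\rb_H,$$
where the adjoint is that of $S(r-s):H\to E$. Moreover,
$$P_{r-s}\varphi(X_s)=\exp\Big(iy_s-\frac12\int_s^r|S(r-\sigma)^*z|^2\,d\sigma\Big).$$
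The scalar It\^o formula gives \eqref{eq:Ito} for $s_1\le r$. If $s_1<r$, each term in \eqref{eq:Ito} is continuous in $L^2(\Omega)$ under bounded pointwise convergence of $\varphi$. The functional monotone class theorem gives the result for scalar $\varphi$, and we apply this to each coordinate.
\end{proof}

\begin{lemma}\label{lem:cons}
Let $\beta<\frac12$ and let $X$ be admissible.
\begin{enumerate}[\rm(1)]
\item For $0\le s_0<r\le T$ and bounded Borel $\varphi:E\to\R$,
\begin{equation}\label{eq:Duh}
\E_{s_0}\varphi(X_r)=P_{r-s_0}\varphi(X_{s_0})+\E_{s_0}\int_{s_0}^rN_{r-s}\varphi(X_s)b_s\,ds.
\end{equation}
This remains true if $\varphi$ is $\F_{s_0}\otimes\mathscr B(E)$-measurable and bounded by an integrable random variable.
\item For $0\le s_0<r\le T$ and bounded Borel $\varphi:E\to\K$,
\begin{equation}\label{eq:sq}
\E_{s_0}\int_{s_0}^r|DP_{r-s}\varphi(X_s)|^2\,ds\le C\|\varphi\|_\infty^2 .
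\end{equation}
\item For $0<\e<t\le T$ and bounded Borel $g:E\to[0,\infty)$,
\begin{equation}\label{eq:Kry}
\E g(X_t)\le C\e^{\frac12-\beta}\|g\|_\infty+e^{C/\e}\big(\E\, g^2(S(t)X_0+Z_t)\big)^{1/2}.
\end{equation}
\item If $\sup_{r,x}(t-r)^\beta|F_r(x)|<\infty$, then for $0\le s\le t$ the potential $u$ of $F$ satisfies, almost surely,
\begin{equation}\label{eq:IT}
\int_s^tF_r(X_r)\,dr=u(s,X_s)+\int_s^tNu(r,X_r)b_r\,dr+\int_s^tDu(r,X_r)\,dW_H(r).
\end{equation}
\end{enumerate}
\end{lemma}

\begin{proof}
The kernel $\tau^{-\frac12-\beta}$ in \eqref{eq:N} is integrable at $0$.

(1) For exponentials this follows from Lemma \ref{lem:Ito}. We may multiply by indicators of sets in $\F_{s_0}$. The monotone class theorem and truncation give the general case.

(2) By \eqref{eq:N}, the stochastic integral in \eqref{eq:Ito} is bounded by $C\|\varphi\|_\infty$. Apply the It\^o isometry and let $s_1\uparrow r$.

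(3) By (1), $\E g(X_t)\le\E P_\e g(X_{t-\e})+C\e^{\frac12-\beta}\|g\|_\infty$. The variable $X_{t-\e}$ differs from $S(t-\e)X_0+Z_{t-\e}$ by an element of $H$ of norm at most $C$. Now use \eqref{eq:Har}, Jensen's inequality and the Markov property of the linear equation.

(4) For $F_r(x)=\one_I(r)e^{i\lb x,z\rb_E}$ with $I$ an interval, integrate \eqref{eq:Ito} with $s_1=r$ over $r$ and use the stochastic Fubini theorem. By \eqref{eq:HS}, \eqref{eq:N} and the monotone class theorem, \eqref{eq:IT} extends to bounded Borel $F$. In general, apply this to $\one_{\{r<t-1/n\}}F_r$ and use dominated convergence.
\end{proof}

\section{Maximal $L^2$-regularity along trajectories}

In this section $0<\beta<\frac12$ and $T\le1$. For $\alpha\in(0,\frac12]$ and a progressively measurable $H$-valued process $\eta$ we set
$$
\nnn\eta\nnn_\alpha=\sup_{0\le t\le T}\|\eta_t\|_2+\sup_{0\le s<t\le T}\frac{\|\eta_t-S(t-s)\eta_s\|_2}{(t-s)^\alpha}.
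$$
Suppose that $X$ and $Y$ are admissible and $X_0-Y_0\in L^2(\Omega;H)$. Then $\eta=X-Y$ takes values in $H$ and $|\eta_t-S(t-s)\eta_s|\le C(t-s)^{1-\beta}$, so $\nnn\eta\nnn_\alpha<\infty$.

Two derivatives of $P_\tau$ cost a factor $\tau^{-1}$, which is not integrable. The next theorem shows that along admissible processes the potential nevertheless gains two full derivatives.

\begin{theorem}\label{thm:MR}
Let $F:[0,T)\times E\to\K$ be Borel with $|F_r(x)|\le f(r)$, where $f\in L^2(0,T)$, and let $u$ be its potential. If $X$ and $Y$ are admissible and $X_0-Y_0\in L^2(\Omega;H)$, then
$$
\E\int_0^T|Du(s,X_s)-Du(s,Y_s)|^2_{\calL_2(H,\K)}\,ds\le C\,\|f\|_{L^2(0,T)}^2\,\nnn X-Y\nnn_\alpha^2,
$$
where $C$ depends only on $M$, $\beta$, $K$ and $\alpha$.
\end{theorem}

\begin{proof}
Extend $F$ and $f$ by zero to $r\ge T$. For $a\in(0,1)$ define the following functions on $E$:
$$
\phi_{s,a}=DP_aF_{s+a},\qquad \psi_{s,a}=\big(P_{a/2}|DP_{a/2}F_{s+a}|^2\big)^{1/2}.
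$$
By \eqref{eq:comm}, $\phi_{s,a}=P_{a/2}(DP_{a/2}F_{s+a})\circ S(a/2)$. We apply \eqref{eq:Dj} with values in $\calL_2(H,\K)$, and then \eqref{eq:HS}, to get
\begin{equation}\label{eq:phi}
|D_h^j\phi_{s,a}|\le Ca^{-j/2}|h|^j\psi_{s,a}\quad(j=0,1,2),\qquad \psi_{s,a}\le Ca^{-1/2}f(s+a).
\end{equation}

We claim that for every admissible $X$, every $\eta$ with $\nnn\eta\nnn_\alpha\le1$ and every $\e\in(0,1)$,
\begin{equation}\label{eq:claim}
\E\int_0^T\Big|\int_\e^1D_{\eta_s}\phi_{s,a}(X_s)\,da\Big|^2ds\le C\|f\|_{L^2}^2 .
\end{equation}
This implies the theorem. Indeed, with $\eta=X-Y$,
$$
\int_\e^1\big(\phi_{s,a}(X_s)-\phi_{s,a}(Y_s)\big)\,da=\int_0^1\!\!\int_\e^1D_{\eta_s}\phi_{s,a}(Y_s+\lambda\eta_s)\,da\,d\lambda ,
$$
and each process $Y+\lambda\eta$ is admissible. By \eqref{eq:phi}, the left-hand side converges to $Du(s,X_s)-Du(s,Y_s)$ for almost all $s$ as $\e\downarrow0$. It remains to use homogeneity in $\eta$, Jensen's inequality and Fatou's lemma.

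\smallskip
{\em Step 1:} A weighted square function estimate. Fix $r\in(0,T)$ and put $w_s=\psi_{s,r-s}(X_s)^2$ for $s<r$. We show that
\begin{equation}\label{eq:wsq}
\E\int_0^r|\eta_s|^2w_s\,ds\le Cf(r)^2 .
\end{equation}
Let $s'=\frac12(s+r)$. Apply \eqref{eq:Duh} on $[s,s']$ to the function $|DP_{r-s'}F_r|^2$, which is bounded by $Cf(r)^2/(r-s)$. By \eqref{eq:N},
$$
w_s\le\E_s|DP_{r-s'}F_r(X_{s'})|^2+C(r-s)^{-\frac12-\beta}f(r)^2 .
$$
Integrating in $s$ and using \eqref{eq:sq}, we find
\begin{equation}\label{eq:Carl}
\E_{\sigma}\int_{\sigma}^rw_s\,ds\le Cf(r)^2,\qquad0\le\sigma<r.
\end{equation}

Let $s_k=(1-2^{-k})r$ for $k\ge0$. Put $d_0=\eta_0$ and $d_k=\eta_{s_k}-S(s_k-s_{k-1})\eta_{s_{k-1}}$ for $k\ge1$. Then $d_k$ is $\F_{s_k}$-measurable and $\|d_k\|_2\le2^{-k\alpha}$. For $s\in[s_k,s_{k+1})$,
$$
\eta_s=e_s+\sum_{j=0}^kS(s-s_j)d_j,\qquad e_s:=\eta_s-S(s-s_k)\eta_{s_k}.
$$
Since $s-s_k\le r-s$, we have $\|e_s\|_2\le(r-s)^\alpha$. We now use Minkowski's inequality for the measure $w_s\,ds\,d\P$. For the term $e_s$ we use $w_s\le Cf(r)^2/(r-s)$, and for the term $d_j$ we use \eqref{eq:Carl} with $\sigma=s_j$. This gives
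$$
\Big(\E\int_0^r|\eta_s|^2w_s\,ds\Big)^{1/2}\le Cf(r)\Big[\Big(\int_0^r(r-s)^{2\alpha-1}ds\Big)^{1/2}+\sum_{j\ge0}2^{-j\alpha}\Big],
$$
which proves \eqref{eq:wsq}. Integrating \eqref{eq:wsq} over $r=s+a$ we obtain
\begin{equation}\label{eq:q}
\int_0^1q(a)^2\,da\le C\|f\|_{L^2}^2,\qquad q(a)^2:=\E\int_0^T|\eta_s|^2\psi_{s,a}(X_s)^2\,ds.
\end{equation}

\smallskip
{\em Step 2:} Freezing the direction. Fix $s\in(0,T)$ and $0<a<a'<1$. Write $\phi,\psi$ for $\phi_{s,a},\psi_{s,a}$ and $\phi',\psi'$ for $\phi_{s,a'},\psi_{s,a'}$, and put $m=f(s+a)f(s+a')$. We estimate
$$
I(s,a,a')=\E\big\lb D_{\eta_s}\phi(X_s),D_{\eta_s}\phi'(X_s)\big\rb .
$$
Let
$$\ell=\min\{s,\sqrt a\},\qquad \zeta=\eta_{s-\ell},\qquad h=S(\ell)\zeta.$$
Then $\|\zeta\|_2\le1$, $|h|\le M|\zeta|$ and $\|\eta_s-h\|_2\le a^{\alpha/2}$. By \eqref{eq:phi}, replacing $\eta_s$ by $h$ in both factors changes $I$ by at most $Ca^{\alpha/2}(aa')^{-1}m$.

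Next we move one derivative from the finer scale $a$ to the coarser scale $a'$:
\begin{equation}\label{eq:Leib}
\lb D_h\phi,D_h\phi'\rb=D_hG-\lb\phi,D_h^2\phi'\rb,\qquad G:=\lb\phi,D_h\phi'\rb .
\end{equation}
Using \eqref{eq:phi}, $|h|^2\le2|\eta_s|^2+2|\eta_s-h|^2$ and $a<a'<1$, we get
\begin{equation}\label{eq:mainterm}
\E|\lb\phi,D_h^2\phi'\rb(X_s)|\le\frac C{a'}\E\big[|\eta_s|^2\psi(X_s)\psi'(X_s)\big]+\frac{Ca^{\alpha/2}m}{aa'} .
\end{equation}

\smallskip
{\em Step 3:} The term $D_hG$. The function $G$ is $\F_{s-\ell}\otimes\mathscr B(E)$-measurable and smooth. By \eqref{eq:phi},
$$
\|G\|_\infty\le\frac{Cm|\zeta|}{a^{1/2}a'},\qquad\|D_hG\|_\infty\le\frac{Cm|\zeta|^2}{aa'} .
$$
For $0<\tau\le\ell$, \eqref{eq:comm} gives $P_\tau D_hG=D_{S(\ell-\tau)\zeta}P_\tau G$. Together with \eqref{eq:Dj}, the two bounds above yield
$$
\|P_\tau D_hG\|_\infty\le C\min\{\tau^{-1/2},a^{-1/2}\}\,\frac{m|\zeta|^2}{a^{1/2}a'} .
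$$
We apply \eqref{eq:Duh} on $[s-\ell,s]$ to $D_hG$ and use the second bound in \eqref{eq:N}:
\begin{align*}
|\E D_hG(X_s)|&\le C\Big(\ell^{-1/2}+\int_0^\infty\tau^{-\frac12-\beta}\min\{\tau^{-1/2},a^{-1/2}\}\,d\tau\Big)\frac m{a^{1/2}a'}\\
&\le C\big(s^{-1/2}+a^{-1/4}+a^{-\beta}\big)\frac m{a^{1/2}a'} .
\end{align*}
Put $\kappa=\min\{\frac\alpha2,\frac14,\frac12-\beta\}>0$. Combining the last estimate with \eqref{eq:Leib} and \eqref{eq:mainterm}, we arrive at
\begin{equation}\label{eq:I}
|I(s,a,a')|\le\frac C{a'}\Big(\E\big[|\eta_s|^2\psi(X_s)\psi'(X_s)\big]+a^{\kappa-1}m+(sa)^{-1/2}m\Big).
\end{equation}

\smallskip
{\em Step 4:} Integration over the scales. The left-hand side of \eqref{eq:claim} equals
$$2\int_0^T\!\!\iint_{\e<a<a'<1}I(s,a,a')\,da\,da'\,ds.$$
We integrate the three terms in \eqref{eq:I} separately. By the inequalities of Cauchy--Schwarz and Hardy, and by \eqref{eq:q}, the first contributes at most a constant times
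$$
\int_0^1q(a')\,\frac1{a'}\int_0^{a'}q(a)\,da\,da'\le2\int_0^1q(a)^2\,da\le C\|f\|_{L^2}^2 .
$$
Since $\int_0^Tm\,ds\le\|f\|_{L^2}^2$, the second contributes at most $C\kappa^{-2}\|f\|_{L^2}^2$. In the third we substitute $r=s+a$, $r'=s+a'$ and use
$$
\int_0^r\frac{ds}{\sqrt{s(r-s)}\,(r'-s)}=\frac\pi{\sqrt{r'(r'-r)}} .
$$
Writing $r=\lambda r'$, we bound its contribution by a constant times
$$
\int_0^1\frac1{\sqrt{1-\lambda}}\int_0^\infty f(\lambda r')f(r')\,dr'\,d\lambda\le\|f\|_{L^2}^2\int_0^1\frac{d\lambda}{\sqrt{\lambda(1-\lambda)}}=\pi\|f\|_{L^2}^2 .
$$
This proves \eqref{eq:claim}.
\end{proof}

\section{The main result}

We consider the equation
\begin{equation}\tag{SE}\label{SE}
\left\{\begin{aligned}
dX(t)+AX(t)\,dt&=\Lambda B(t,X(t))\,dt+dW_H(t),\qquad t\in[0,T],\\
X(0)&=x_0,
\end{aligned}\right.
\end{equation}
in which $\Lambda$ enters only through the operators $R(t)$.

\medskip\noindent
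{\bf Hypothesis (H).} Conditions (HS) and (HR) hold with $\beta<\frac12$, and:
\begin{enumerate}
\item[(HB)] The function $B:[0,T]\times E\to V$ is Borel and $|B|\le K$.
\item[(H$x_0$)] The initial value $x_0:\Omega\to E$ is $\F_0$-measurable.
\end{enumerate}

\begin{definition}\label{def:sol}
A progressively measurable $E$-valued process $X$ is a {\em solution} of \eqref{SE} if for all $t\in[0,T]$, almost surely,
$$
X_t=S(t)x_0+\int_0^tR(t-s)B(s,X_s)\,ds+Z_t .
$$
It is a {\em strong solution} if it is adapted to the augmented filtration generated by $x_0$ and $W_H$.
\end{definition}

Thus `strong' has its probabilistic meaning. We always use the version given by the right-hand side, and uniqueness is understood up to modification.

\begin{theorem}\label{thm:main}
Under Hypothesis {\rm(H)} the following assertions hold.
\begin{enumerate}[\rm(i)]
\item The problem \eqref{SE} has exactly one solution, and this solution is strong.
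\item If $X$ and $Y$ are the solutions with initial values $x_0$ and $y_0$, and $x_0-y_0\in L^2(\Omega;H)$, then
$$
\sup_{t\in[0,T]}\E|X_t-Y_t|_H^2\le C\,\E|x_0-y_0|_H^2,
$$
where $C$ depends only on $M$, $\beta$, $K$ and $T$.
\end{enumerate}
\end{theorem}

\begin{proof}
Enlarging $M$ if necessary, we may assume that $\beta>0$. Put $\alpha=\frac12(\frac12-\beta)$. For an admissible process $X$ with drift $b$ we define its defect by
$$
\Delta(X)=\|b-B(\cdot,X)\|_{L^2((0,T)\times\Omega;V)}.
$$
In Steps 1--3 we show that all admissible $X,Y$ with $X_0-Y_0\in L^2(\Omega;H)$ satisfy
\begin{equation}\label{eq:stab}
\sup_{t\in[0,T]}\|X_t-Y_t\|_2\le C\big(\|X_0-Y_0\|_2+\Delta(X)+\Delta(Y)\big).
\end{equation}
This gives uniqueness and (ii). Admissibility is preserved when the origin of time is shifted. By iteration it therefore suffices to prove \eqref{eq:stab} for $T\le T_0$, where $T_0\in(0,1]$ depends only on $M$, $\beta$ and $K$.

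\smallskip
{\em Step 1:} The Kolmogorov equation. Fix $t\in(0,T]$. We look for a function $F:[0,t)\times E\to H$ whose potential $u$ satisfies
\begin{equation}\label{eq:Kol}
F_r(x)=\big(R(t-r)+Nu(r,x)\big)B(r,x).
\end{equation}
We work in the Banach space of Borel functions with norm $\|F\|=\sup_{r,x}(t-r)^\beta|F_r(x)|$. By \eqref{eq:N},
$$
\|Nu(r,x)\|\le C\|F\|\int_r^t(\sigma-r)^{-\frac12-\beta}(t-\sigma)^{-\beta}\,d\sigma\le CT^{2\alpha}\|F\|(t-r)^{-\beta}.
$$
If $T_0$ is small, the right-hand side of \eqref{eq:Kol} is a contraction with constant $\frac12$. By \eqref{eq:HS}, its fixed point satisfies
\begin{equation}\label{eq:ub}
|F_r(x)|+\|Nu(r,x)\|\le C(t-r)^{-\beta},\qquad|Du(r,x)|\le C(t-r)^{2\alpha}.
\end{equation}

\smallskip
{\em Step 2:} The transformed equation. Let $X$ be admissible with drift $b$, and let $0\le s<t$. Inserting \eqref{eq:Kol} into \eqref{eq:IT} and rearranging, we get
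\begin{equation}\label{eq:trans}
\begin{aligned}
\int_s^tR(t-r)b_r\,dr&=u(s,X_s)+\int_s^tDu(r,X_r)\,dW_H(r)\\
&\quad+\int_s^t\big(R(t-r)+Nu(r,X_r)\big)\big(b_r-B(r,X_r)\big)\,dr.
\end{aligned}
\end{equation}
By \eqref{eq:ub} and the Cauchy--Schwarz inequality, the last term has norm at most $C(t-s)^{2\alpha}\Delta(X)$ in $L^2(\Omega;H)$.

\smallskip
{\em Step 3:} Absorption. Let $\eta=X-Y$ and subtract the identities \eqref{eq:trans} for $X$ and $Y$. On the left we obtain $\eta_t-S(t-s)\eta_s$. By \eqref{eq:ub},
$$|u(s,X_s)-u(s,Y_s)|\le C(t-s)^{2\alpha}|\eta_s|.$$
On $(s,t)$ the function $u$ coincides with the potential of $\one_{(s,t)}F$. This function is bounded by $f(r)=C\one_{(s,t)}(r)(t-r)^{-\beta}$, and $\|f\|_{L^2}\le C(t-s)^{2\alpha}$. The It\^o isometry and Theorem \ref{thm:MR} give
$$
\Big\|\int_s^t\big(Du(r,X_r)-Du(r,Y_r)\big)\,dW_H(r)\Big\|_2\le C(t-s)^{2\alpha}\nnn\eta\nnn_\alpha .
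$$
None of the constants depends on $t$. Hence, for all $0\le s<t\le T$,
$$
\|\eta_t-S(t-s)\eta_s\|_2\le C(t-s)^{2\alpha}\big(\nnn\eta\nnn_\alpha+\Delta(X)+\Delta(Y)\big),
$$
and therefore
$$
\nnn\eta\nnn_\alpha\le M\|\eta_0\|_2+CT^\alpha\big(\nnn\eta\nnn_\alpha+\Delta(X)+\Delta(Y)\big).
$$
Since $\nnn\eta\nnn_\alpha$ is finite, \eqref{eq:stab} follows once $CT_0^\alpha\le\frac12$.

\smallskip
{\em Step 4:} Approximation of the drift. From now on $T$ is arbitrary again. Let $\nu(dt,dx)=dt\,\P(S(t)x_0+Z_t\in dx)$. This is a finite Borel measure on $[0,T]\times E$, so there are Lipschitz functions $B_n$ converging to $B$ in $L^2(\nu;V)$. After composing with a radial retraction we have $|B_n|\le K$. Put
$$
\omega_n=\sup_Y\|(B_n-B)(\cdot,Y)\|_{L^2((0,T)\times\Omega;V)},
$$
where $Y$ ranges over the admissible processes with $Y_0=x_0$. Applying \eqref{eq:Kry} to $g=|B_n-B|^2(t,\cdot)$ for $t>\e$, we find
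$$
\omega_n^2\le4K^2\e+C\e^{\frac12-\beta}+Ce^{C/\e}\|B_n-B\|_{L^2(\nu;V)} .
$$
Thus $\omega_n\to0$. Moreover, for two such processes $Y,Y'$ and every $k$,
\begin{equation}\label{eq:cont}
\|B(\cdot,Y)-B(\cdot,Y')\|_{L^2((0,T)\times\Omega;V)}\le2\omega_k+C_k\sup_{t\le T}\|Y_t-Y'_t\|_2,
\end{equation}
where $C_k$ depends on the Lipschitz constant of $B_k$ along $H$.

\smallskip
{\em Step 5:} Existence. Picard iteration for the $H$-valued process $X-S(\cdot)x_0-Z$ gives a strong solution $X^n$ of \eqref{SE} with $B$ replaced by $B_n$. It is admissible and $\Delta(X^n)\le\omega_n$. By \eqref{eq:stab}, $\sup_t\|X^n_t-X^m_t\|_2\to0$ as $n,m\to\infty$. By \eqref{eq:cont}, the drifts $B_n(\cdot,X^n)$ converge in $L^2((0,T)\times\Omega;V)$ to some $b$ with $|b|\le K$.

Let $X$ be the admissible process with drift $b$ and $X_0=x_0$. Since $\beta<\frac12$, we have $\sup_t\|X_t^n-X_t\|_2\to0$. A second application of \eqref{eq:cont} shows that $b=B(\cdot,X)$. Hence $X$ is a solution, and it is strong because each $X^n$ is.
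\end{proof}

\begin{remark}
Take $E=H=V=\R^d$ and $S(t)=R(t)=I$. Part (ii) then says that the mean square Lipschitz constant in Veretennikov's theorem is bounded in terms of $T$ and $\sup|B|$, independently of $d$.
\end{remark}

\section{Extensions of the main result}\label{sec:ext}

\subsection{The unbounded case}
For an arbitrary Borel function $B$, we call a solution $X$ \emph{regular} if $t\mapsto B(t,X_t)$ belongs to $L^\infty(0,T;V)$ almost surely. If $B$ is bounded on bounded sets, every solution with continuous paths is regular.

\begin{theorem}\label{thm:loc}
Assume {\rm(HS)}, {\rm(HR)} with $\beta<\frac12$, and {\rm(H$x_0$)}. Let $B:[0,T]\times E\to V$ be Borel.
\begin{enumerate}[\rm(i)]
\item There is at most one regular solution of \eqref{SE}, and any regular solution is strong.
\item If $|B(t,x)|\le c(1+|x|_E)$ and $Z$ has bounded paths, a regular solution exists.
\end{enumerate}
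\end{theorem}

\begin{proof}
For an integer $K\ge1$ let $B^K=\one_{\{|B|\le K\}}B$, and let $X^K$ be the strong solution with drift $B^K$.

(i) Let $X$ be a regular solution and define the stopping time
$$
\tau_K=\inf\Big\{t:\int_0^t\one_{\{|B(s,X_s)|>K\}}\,ds>0\Big\}\wedge T .
$$
Choose $B_n$ and $\omega_n$ for $B^K$ as in Step 4 above. Picard iteration gives an admissible process $Y^n$ starting at $x_0$ with drift
$$\one_{\{t\le\tau_K\}}B^K(t,X_t)+\one_{\{t>\tau_K\}}B_n(t,Y_t^n).$$
It agrees with $X$ on $[0,\tau_K]$, so its defect with respect to $B^K$ is at most $\omega_n$. By \eqref{eq:stab}, $\|Y^n_t-X_t^K\|_2\to0$. Hence $X_t=X_t^K$ almost surely on $\{t\le\tau_K\}$. Almost surely $\tau_K=T$ for large $K$, and so $X_t=\lim_KX_t^K$.

(ii) By the singular Gronwall lemma, $\sup_t|X_t^K|_E\le\Xi$ for a finite random variable $\Xi$ which does not depend on $K$. For $K'>K$, apply the proof of (i) to the drift $B^{K'}$. It shows that $X^{K'}=X^K$ on $\{c(1+\Xi)\le K\}$. On this event $B^K(\cdot,X^K)=B(\cdot,X^K)$. Thus $\lim_KX^K$ is a regular solution.
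\end{proof}

\subsection{The critical case}
If $\beta=\frac12$, the term $Nu\,B$ in \eqref{eq:Kol} has the same order as the Ornstein--Uhlenbeck operator, and a short time interval no longer makes it small. As in \cite[Theorems 4.5 and 5.2]{NVW}, we freeze the coefficient and absorb the remainder by a maximal regularity estimate, here in H\"older spaces. Priola \cite{Pri} used localisation and H\"older estimates to prove uniqueness in law at this exponent.

\begin{theorem}\label{thm:crit}
Assume {\rm(HS)} and {\rm(HR)} with $\beta=\frac12$, and let $\theta\in(0,1)$. Let $B:[0,T]\times E\to V$ be Borel. Suppose that each point of $E$ has a neighbourhood on which $B(t,\cdot)$ is bounded and $\theta$-H\"older continuous, uniformly in $t$. Then any two solutions of \eqref{SE} with continuous paths in $E$ and the same initial value are indistinguishable.
\end{theorem}

\begin{proof}
Constants may now depend on $\theta$ and on the embedding of $H$ into $E$. For a function $\varphi$ on $E$ put
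$$[\varphi]=\sup_{x\in E,\ 0\ne h\in H}|h|^{-\theta}|\varphi(x+h)-\varphi(x)|.$$

{\em Step 1:} Smoothing estimates. Let $\varphi:E\to H$ be bounded and Borel with $[\varphi]<\infty$, and let $0\ne h\in H$. Put $\sigma=\|\xi_\tau(h)\|_2$, $g=\xi_\tau(h)/\sigma$ and $k=S(\tau)h/\sigma$. Then $g$ is standard Gaussian and $\E(gZ_\tau)=k$, so $Z_\tau-gk$ is independent of $g$. From $S(\tau)h=\tau^{-1}\int_0^\tau S(\tau-r)S(r)h\,dr$ we get $|k|\le M\sqrt\tau$. By \eqref{eq:CM},
$$
D_hP_\tau\varphi(x)=\sigma\,\E\big[g\big(\varphi(S(\tau)x+Z_\tau)-\varphi(S(\tau)x+Z_\tau-gk)\big)\big].
$$
Hence $|D_hP_\tau\varphi|\le C\tau^{(\theta-1)/2}[\varphi]\,|h|$. We insert this into the definition of $N_\tau$ and into the identity $D_hDP_\tau\varphi=DP_{\tau/2}(D_{S(\tau/2)h}P_{\tau/2}\varphi)$. With \eqref{eq:Dj} and \eqref{eq:HS} this gives
\begin{equation}\label{eq:hol}
\begin{gathered}
\|N_\tau\varphi\|\le C\tau^{\frac\theta2-1}[\varphi],\qquad\|D_hN_\tau\varphi\|\le C\tau^{\frac{\theta-3}2}[\varphi]\,|h|,\\
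|D_hDP_\tau\varphi|_{\calL_2}\le C\tau^{\frac\theta2-1}[\varphi]\,|h|.
\end{gathered}
\end{equation}

{\em Step 2:} Maximal H\"older regularity. For $t\le T\wedge1$ let $\mathscr Y$ be the Banach space of Borel functions $F:[0,t)\times E\to H$ which are continuous in $x$ and satisfy
$$\|F\|_{\mathscr Y}=\sup_{r<t}\,(t-r)^{1/2}\big(\|F_r\|_\infty+[F_r]\big)<\infty.$$
If $\|F\|_{\mathscr Y}\le1$, then
\begin{gather}
\|Nu(s,\cdot)\|_\infty\le C(t-s)^{\frac{\theta-1}2},\qquad[Nu(s,\cdot)]\le C(t-s)^{-\frac12},\label{eq:Sch}\\
|Du(s,x+h)-Du(s,x)|\le C(t-s)^{\frac{\theta-1}2}|h|.\label{eq:Lip}
\end{gather}
The first and the last bound follow by integrating \eqref{eq:hol}. For the second, \eqref{eq:hol} bounds $\|Nu(s,x+h)-Nu(s,x)\|$ by
$$
C\int_s^t\mu(r-s)(t-r)^{-1/2}\,dr,\qquad\mu(\tau)=\tau^{\frac\theta2-1}\min\{1,|h|\tau^{-1/2}\}.
$$
For $r<\frac12(s+t)$ use $\int_0^\infty\mu(\tau)\,d\tau=C|h|^\theta$. For the remaining $r$ use $\mu(\tau)\le|h|^\theta\tau^{-1}$.

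The identity \eqref{eq:IT} holds for $F\in\mathscr Y$ and admissible $X$. To see this, apply \eqref{eq:Ito} to $F_r$ with $(s_1,r)$ replaced by $(r,r+\e)$, and integrate over $r$. This gives \eqref{eq:IT} for the functions $P_\e F_r$. They are bounded in $\mathscr Y$ and converge pointwise to $F_r$ as $\e\downarrow0$. By \eqref{eq:HS} and \eqref{eq:hol}, dominated convergence applies to each term.

{\em Step 3:} Freezing the drift. Let $O$ be an open ball in $E$ with centre $z$ and radius $\rho\le1$, on whose closure $B$ is bounded and has H\"older constant at most $L$. Let $\pi$ be the radial retraction onto $\overline O$. Put
$$
m_r=\int_0^rR(r-s)B(s,z)\,ds,\qquad\widetilde B(r,x)=B(r,\pi(x+m_r))-B(r,z).
$$
Then $|\widetilde B|\le L\rho^\theta$ and $[\widetilde B(r,\cdot)]\le CL$. By \eqref{eq:Sch}, the linear map $F\mapsto Nu\,\widetilde B$ acts on $\mathscr Y$ with norm at most $CL(\rho^\theta+t^{\theta/2})$. Continuity in $x$ is preserved by dominated convergence. Choose $\rho$ and $t_O>0$ so small that this norm is at most $\frac12$ for $t\le t_O$. For such $t$, equation \eqref{eq:Kol} with $\widetilde B$ in place of $B$ has a solution in $\mathscr Y$, with norm bounded independently of $t$.

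{\em Step 4:} Local uniqueness. Let $X,Y$ be continuous solutions with possibly different initial values. Put $\Omega_0=\{X_0=Y_0\}$, and let $\tau$ be the first time at which one of them lies outside $O$, with $\inf\varnothing=\infty$. Let $\widetilde X$ be the admissible process starting at $X_0$ with drift $\one_{\{s<\tau\}}(B(s,X_s)-B(s,z))$, and define $\widetilde Y$ in the same way. For $s<\tau$ we have $\widetilde X_s=X_s-m_s$, and the drift equals $\widetilde B(s,\widetilde X_s)$.

For $t\le t_O$, the last term of \eqref{eq:trans} therefore vanishes on $\{t<\tau\}$. On $\Omega_0\cap\{t<\tau\}$ we obtain
$$
X_t-Y_t=\int_0^t\one_{\Omega_0\cap\{s<\tau\}}\big(Du(s,\widetilde X_s)-Du(s,\widetilde Y_s)\big)\,dW_H(s).
$$
The function $e(t)=\E\,\one_{\Omega_0\cap\{t<\tau\}}|X_t-Y_t|_H^2$ is bounded. By \eqref{eq:Lip} it satisfies
$$e(t)\le C_L\int_0^t(t-s)^{\theta-1}e(s)\,ds,\qquad t\le t_O.$$
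Hence $e=0$ on $[0,t_O]$. The argument applies from any deterministic initial time, with the same $O$ and $t_O$.

{\em Step 5:} Global uniqueness. Cover $E$ by countably many balls as in Step 3. Let $X_0=Y_0$ and $\sigma=\inf\{t:X_t\ne Y_t\}$. On $\{\sigma<T\}$, the point $X_\sigma=Y_\sigma$ lies in one of these balls $O$. By continuity there are rationals $0\le q\le\sigma<q'<T$ with $q'-q\le t_O$ such that both paths stay in $O$ on $[q,q']$. Since $X_q=Y_q$, Step 4 shows that $X=Y$ on $[q,q']$, outside a null set depending on $(O,q,q')$. This contradicts the definition of $\sigma$. There are only countably many triples, so $\P(\sigma<T)=0$.
\end{proof}

\section{Parabolic SPDEs with irregular drift}\label{sec:appl}

\subsection{Main result}
Let $-A$ generate an exponentially stable analytic $C_0$-semigroup $S$ on a Hilbert space $E$, and let $W$ be a cylindrical Brownian motion in $E$. Let $\gamma,\delta\ge0$ and assume that
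\begin{equation}\label{eq:trace}
\int_0^T|A^{-\delta}S(t)|_{\calL_2(E)}^2\,dt<\infty .
\end{equation}
This is exactly the condition for the linear equation to have an $E$-valued solution. Consider
\begin{equation}\label{eq:par}
dX+AX\,dt=A^\gamma B(t,X)\,dt+A^{-\delta}\,dW,\qquad X(0)=x_0 .
\end{equation}

\begin{corollary}\label{cor}
Let $B:[0,T]\times E\to E$ be Borel and let $x_0\in E$ be arbitrary.
\begin{enumerate}[\rm(i)]
\item If $\gamma+\delta<\frac12$ and $B$ is bounded, then \eqref{eq:par} has exactly one solution, and it is strong. For $\gamma=\delta=0$ this holds for every $C_0$-semigroup satisfying \eqref{eq:trace}.
\item If $\gamma+\delta=\frac12$ and $B$ is locally bounded and locally $\theta$-H\"older continuous in $x$, uniformly in $t$, for some $\theta>0$, then \eqref{eq:par} has at most one continuous solution.
\end{enumerate}
\end{corollary}

\begin{proof}
Let $H$ be the domain of $A^\delta$ with norm $|A^\delta\cdot|_E$. Then $A^{-\delta}W$ is a cylindrical Brownian motion in $H$, and (HS) follows from \eqref{eq:trace}. With $V=E$ and $R(t)=A^\gamma S(t)$, analyticity gives (HR) with $\beta=\gamma+\delta$. If $\gamma=\delta=0$, analyticity and stability are not needed. Now apply Theorems \ref{thm:main} and \ref{thm:crit}.
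\end{proof}

\begin{example}[Reaction-diffusion systems]
Let $\mathcal O\subseteq\R^d$ be a smooth bounded domain with $d\le3$. Let $E=L^2(\mathcal O;\R^n)$ and let $-A$ be the Dirichlet Laplacian. By Weyl's law, \eqref{eq:trace} holds if $\delta>\frac{d-2}4$. For such $\delta\in[0,\frac12)$, the system
$$du=\big(\Delta u+B(t,u)\big)\,dt+(-\Delta)^{-\delta}\,dW$$
has a unique strong solution for every initial value and every bounded Borel $B:[0,T]\times E\to E$.
\end{example}

\begin{example}[Fourth order equations]
Let $E=H=L^2(\mathbb T^d)$ with $d\le3$ and $A=\Delta^2$, so that (HS) holds. The operators $R(t)=e^{-t\Delta^2}{\rm div}$ on $V=L^2(\mathbb T^d;\R^d)$ satisfy (HR) with $\beta=\frac14$. A bounded Borel function $f:\R\to\R^d$ induces a bounded Borel map from $E$ to $V$, by the monotone class theorem. Hence
$$du+\Delta^2u\,dt={\rm div}f(u)\,dt+dW$$
has a unique strong solution for every initial value.

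The operators $R(t)=\Delta e^{-t\Delta^2}$ on $V=E$ satisfy (HR) with $\beta=\frac12$. Hence continuous solutions of
$$du+\Delta^2u\,dt=\Delta f(u)\,dt+dW$$
are pathwise unique if $f:\R\to\R$ is the sum of a globally Lipschitz and a globally H\"older continuous function.
\end{example}

\subsection{Discussion}
The closest earlier result is that of \cite{DFPR}. It concerns $\gamma=\delta=0$ and a positive self-adjoint $A$ such that $A^{-1+\e}$ is of trace class for some $\e>0$. It was extended to locally bounded drifts in \cite{DFPR2}. The present results go further in three directions.
\begin{enumerate}
\item[(i)] The exceptional set of initial values in \cite{DFPR,DFPR2} is removed, and for bounded drifts the dependence on the initial value is Lipschitz.
\item[(ii)] For $\gamma=\delta=0$, nothing is required of the semigroup beyond solvability of the linear equation.
\item[(iii)] Measurable drifts are allowed together with coloured noise and with an unbounded operator in front of the drift. The general results on pathwise uniqueness known to us in these situations \cite{ABOS,ABGS,DF} assume H\"older continuity.
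\end{enumerate}
For $\gamma=\frac12$ and $\delta=0$, Corollary \ref{cor}(ii) strengthens the uniqueness in law for locally H\"older drifts in \cite{Pri} to pathwise uniqueness.

The method also has limits.
\begin{enumerate}
\item[(i)$'$] We prove nothing for merely measurable, or merely continuous, drifts when $\gamma+\delta=\frac12$. The uniform bound on $Nu$ which our argument would need is known to fail there \cite{DP}.
\item[(ii)$'$] We do not treat multiplicative noise, which is allowed in \cite{Wang} under a Dini condition. Nor do we treat the range $\gamma+\delta>\frac12$, parts of which are accessible for sufficiently regular H\"older drifts \cite{ABGS}.
\end{enumerate}

\end{document}
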